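\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{question}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cT}{\mathcal T}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Span}{Span}

\title[Mordell--Lang for Zero-Cycles]{A Mordell--Lang Theorem for Zero-Cycles on Hypersurfaces}
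\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a uniform Mordell--Lang theorem for the Chow group of zero-cycles of a very general hypersurface of degree $d\ge (3n+4)/2$ in $\PP^{n+1}$: outside an explicit proper closed subset, at most $A(n,d)^r$ points have their class in a given subgroup of rank $r$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The ground field is $\C$ unless another one is named. For a smooth projective variety $X$ and a $\Q$-subspace $\Gamma\subset \CH_0(X)_\Q$ of finite dimension $r\ge1$, we put
\[
X(\Gamma)=\{p\in X: [p]\in\Gamma\}.
\]
The symbols $\Gamma$ and $r$ keep this meaning throughout. For curves, $X(\Gamma)$ is the subject of the Mordell--Lang conjecture. Its finiteness is due to Faltings \cite{Fal} and Raynaud \cite{Ray}, and it is now known in a uniform version (\cite{DGH} and \cite{Kuh}).

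\begin{thm}[Dimitrov--Gao--Habegger, K\"uhne]\label{T:curves}
For every $g\ge2$ there is a constant $A$ such that $|X(\Gamma)|\le A^r$ for all curves $X$ of genus $g$ and all $\Gamma$.
\end{thm}

In higher dimension the classical theory sees only the image of $X$ in its Albanese variety, so it says nothing about a hypersurface. Yet $\CH_0(X)$ is very large as soon as $p_g(X)>0$ (\cite{Mum} and \cite{Roi}). This paper is about the following problem.

\begin{question}\label{Q:main}
Let $X$ be a very general hypersurface or complete intersection of general type. Is $X(\Gamma)$ always contained in a proper closed subset of $X$? When is it always finite?
\end{question}

What is known concerns small $r$. Voisin (\cite{V94} and \cite{V96}) showed that distinct points on a very general complete intersection of dimension $n$ and type $(d_1,\dots,d_c)$ have distinct classes if $\sum(d_i-1)\ge 2n+2$. Chen, Lewis and Sheng \cite{CLS} proved the same for hypersurfaces of degree $2n+2$. Fakhruddin \cite{Fak} showed that any $k$ points on a very general hypersurface in a fixed variety are linearly independent once the degree is large in terms of $k$. For a given $X$, these results control $X(\Gamma)$ only for $r$ below a bound depending on the degree. We have not seen arbitrary $r$ treated in the literature, and we know of no earlier example of a variety of dimension at least two with trivial Albanese variety for which all $X(\Gamma)$ are finite.

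We remove the restriction on $r$ in two settings. First, in the range of Voisin's theorem we have an explicit bound, which is her theorem when $r=1$.

\begin{thm}\label{T:ci}
Let $X\subset\PP^{n+c}$ be a very general complete intersection of type $d_1\le\dots\le d_c$, and suppose that $j=\sum(d_i-1)-(2n+1)\ge1$. Then for all $\Gamma$,
\[
|X(\Gamma)|\le D^{r-1},\qquad D=\max(2,\lceil d_c/j\rceil).
\]
In particular, $|X(\Gamma)|\le 2^{r-1}$ on a very general hypersurface of degree $d\ge 4n+4$ in $\PP^{n+1}$.
\end{thm}

The same argument works in any ambient variety, and for cycles supported on several points with arbitrary coefficients.

\begin{thm}\label{T:ambient}
Let $Y\subset\PP^M$ be a smooth projective variety of dimension $n+c$, with $n,c\ge1$, and let $k\ge1$. Let $X$ be the intersection of $Y$ with very general hypersurfaces of degrees $d_1,\dots,d_c$, where $\sum d_i$ is large in terms of $Y$ and $k$. There is a constant $A$ such that, for all $\Gamma$, at most $A^r$ sets of $k$ points of $X$ are the support of a zero-cycle with class in $\Gamma$.
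\end{thm}

Second, we go to lower degrees for hypersurfaces $X\subset\PP^{n+1}$, where an exceptional set appears. If $X$ has degree $d$, let
\begin{equation}\label{E:Z}
Z=\{p\in X: \text{some line meets $X$ at $p$ with multiplicity at least } d\}.
\end{equation}
Lines contained in $X$ are allowed. The set $Z$ is closed, and $\dim Z\le 2n+1-d$ for general $X$. All its points have class $o=c_1(\cO_X(1))^n/d$. Our main result is that $Z$ is the only source of infinitely many points.

\begin{thm}\label{T:main}
Let $X\subset\PP^{n+1}$ be a very general hypersurface of degree $d\ge(3n+4)/2$. There is a constant $A=A(n,d)$ such that
\[
|X(\Gamma)\setminus Z|\le A^r
\]
for all $\Gamma$. Thus $X(\Gamma)$ is finite if $o\notin\Gamma$, and it is the union of $Z$ and a finite set if $o\in\Gamma$.
\end{thm}

Since $Z$ is infinite for $d\le 2n$ (see Appendix \ref{S:app}), this settles the second half of Question \ref{Q:main} for hypersurfaces.

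\begin{cor}\label{C:sharp}
Let $X\subset\PP^{n+1}$ be a very general hypersurface of degree $d$, with $n\ge2$. Then $X(\Gamma)$ is finite for all $\Gamma$ if and only if $d\ge 2n+1$.
\end{cor}

For instance, every infinite set of points on a very general quintic surface spans an infinite-dimensional subspace of $\CH_0(X)_\Q$, and its rational equivalence classes of points are finite of bounded size. We do not settle the first half of Question \ref{Q:main} for $n+3\le d<(3n+4)/2$. The word ``very'' should not be removable: for $n\ge 2$ the Bloch--Beilinson conjecture predicts that all $\overline\Q$-points of a hypersurface defined over $\overline\Q$ have the same class.

The closest earlier results in the range of Theorem \ref{T:main} concern a single equivalence class. Riedl and Yang \cite{RY} proved that the other points equivalent to a given point form a set of dimension at most $2n+1-d$. Coskun and Riedl \cite{CR} proved that a point equivalent to a positive-dimensional family of points lies in $Z$ if $d\ge(3n+3)/2$, and that a point equivalent to any other point lies on a line meeting $X$ in at most two points if $d\ge(3n+6)/2$. Bastianelli and Pacienza \cite{BP} located positive-dimensional classes on complete intersections.

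We use the invariant of zero-cycles given by forms on the total space of a family, which is due to Mumford and Voisin, in the version of \cite{CLS}. We let it play the part of Manin's map \cite{Man}. The idea of replacing a group of finite rank by its span over the constants, and then applying B\'ezout's theorem in a jet space, comes from Buium's work on abelian varieties (\cite{Bui92} and \cite{Bui93}). The way a line emerges from multiplication maps in \S\ref{S:deg} goes back to Voisin \cite{V96}, Clemens \cite{Cle} and Clemens--Ran \cite{ClR}.

\section{Infinitesimal invariants of points}\label{S:inv}

Let $\cX\subset\PP^M\times B$ be a smooth projective family of $n$-dimensional varieties over a smooth variety $B$ of dimension $N$. We shrink $B$ whenever convenient. Let $K_0=\C(B)$, let $K$ be an algebraic closure of $K_0$, and let $X$ be the geometric generic fibre. We write $S_j$ for the space of forms of degree $j$ on $\PP^M$, over $\C$ or over $K$ according to context.

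The family is defined over a countable algebraically closed field $\kappa$. A very general $b\in B$ gives an embedding $\kappa(B)\to\C$. This extends to an isomorphism of fields $K\cong\C$, which carries $X\subset\PP^M_K$ to the fibre over $b$. So it suffices to prove our theorems for the $K$-points of $X$.

Let $\cT$ be the pullback of $T_\cX$ to $X$, and put $\cF=\wedge^n\cT\otimes K_X$. Contraction identifies $\cF$ with the pullback of $\Omega_\cX^N\otimes K_B^{-1}$.

\begin{defn}\label{D:delta}
A \emph{jet} at $p\in X(K)$ is a linear retraction $\theta:\cT_p\to T_{X,p}$. For $s\in H^0(X,\cF)$ we put
\[
\delta(p,\theta)(s)=(\wedge^n\theta\otimes 1)\,s(p)\in \wedge^nT_{X,p}\otimes K_{X,p}=K.
\]
The point $p$ is a section of $\cX$ over some \'etale $B'\to B$, and projection along this section is a jet $\theta_p$. We put $\delta(p)=\delta(p,\theta_p)$ and extend $\delta$ linearly to zero-cycles.
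\end{defn}

Up to a fixed sign, $\delta(p)(s)$ is the pullback of the $N$-form $s$ along the section $p$. We shall often restrict $\delta$ to a subspace of $H^0(X,\cF)$ without changing the notation.

\begin{lem}\label{L:const}
Let $C$ be a smooth projective curve over $\C$, and let $z$ be a one-cycle on $X\times_K C_K$ whose components dominate $C_K$. Then the fibres $z_t$, $t\in C(\C)$, all have the same invariant $\delta(z_t)$. In particular, $\delta$ factors through $\CH_0(X)_\Q$.
\end{lem}

\begin{proof}
This is \cite[Lemma 2.3]{CLS}, applied over an \'etale $B'\to B$ on which $z$ and $s$ are defined. We recall the reason. The trace of $s$ along $z$ is a regular $N$-form on $B'\times C$, and its component in $K_{B'}$ is constant along the complete curve $C$.
\end{proof}

Thus $\delta(\Gamma)$ spans a \emph{complex} vector space $\Lambda$ of dimension at most $r$. We count points of $\Lambda$ by the next lemma.

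\begin{lem}\label{L:bezout}
Let $\Sigma\subset K^e$ be an open subset of the zero set of some polynomials of degree at most $D$. Let $\Lambda$ be a complex vector space of dimension at most $r$ and $\iota:\Lambda\to K^e$ a $\C$-linear map. Then $\iota^{-1}(\Sigma)$ is locally closed in $\Lambda$ and has at most $D^r$ irreducible components. If the polynomials are homogeneous and $\Sigma$ is a cone not containing $0$, there are at most $D^{r-1}$ components.
\end{lem}

\begin{proof}
Pull back a polynomial by $\iota$ and expand its coefficients in a basis of $K$ over $\C$. Its vanishing becomes the vanishing of finitely many complex polynomials of no larger degree. So $\iota^{-1}(\Sigma)$ is open in a set cut out by polynomials of degree at most $D$. Each component of that set is a component of the intersection of $\dim\Lambda$ general hypersurfaces of degree $D$ containing it. Now apply B\'ezout's inequality \cite[Example 12.3.1]{Ful}. In the homogeneous case, argue in $\PP(\Lambda)$.
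\end{proof}

\begin{prop}\label{P:gg}
Suppose that $\cF(-j)$ is globally generated, where $j\ge1$.
\begin{enumerate}
\item If $2k-1\le j$, there is a constant $A$ such that, for all $\Gamma$, at most $A^r$ sets of $k$ points support a zero-cycle with class in $\Gamma$ and nonzero coefficients.
\item If $D\ge2$ and $X$ is cut out by forms of degree at most $Dj$, then $|X(\Gamma)|\le D^{r-1}$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $E=H^0(X,\cF(-j))$, and regard $\delta$ as taking values in $W=S_j^\vee\otimes E^\vee$. Choose a vector representing $p$, and let $\mathrm{ev}_p^j\in S_j^\vee$ be evaluation at it. Then
\begin{equation}\label{E:rankone}
\delta(p)=\mathrm{ev}_p^j\otimes u_p ,
\end{equation}
and $u_p\ne0$ by global generation.

(1) An element $w\in W$ defines a linear map $\varphi_w:S_k\to S_{j-k}^\vee\otimes E^\vee$. Let $z=\sum c_ip_i$ have support $H$ consisting of $k$ points. Since $j-k\ge k-1$, the functionals $\mathrm{ev}_{p_i}^{j-k}$ are linearly independent, so \eqref{E:rankone} gives
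\begin{equation}\label{E:kernel}
\ker\varphi_{\delta(z)}=I_H(k).
\end{equation}
The common zeros of $I_H(k)$ are the points of $H$. Hence $\delta(z)$ determines $H$.

Let $\Sigma\subset W$ be the constructible set of $w$ such that $\ker\varphi_w=I_H(k)$ for some set $H\subset X$ of $k$ points. As we are in characteristic zero, $\Sigma$ is a finite union of locally closed sets $\Sigma_\alpha$ on each of which $w\mapsto H$ is a morphism $h_\alpha:\Sigma_\alpha\to\Sym^kX$. These data do not depend on $\Gamma$.

We claim that $h_\alpha$ is constant on each irreducible component of $\Lambda\cap\Sigma_\alpha$. Any two points of a component lie in the image of a smooth connected complex curve $C^\circ\to\Lambda\cap\Sigma_\alpha$. Extending scalars gives a morphism $C^\circ_K\to W$. Since $C^\circ(\C)$ is Zariski dense in $C_K^\circ$, the preimage of $\Sigma_\alpha$ is an open set containing $C^\circ(\C)$. So $h_\alpha$ induces a morphism $C_K\to\Sym^kX$, $t\mapsto H_t$, where $C$ is the smooth completion of $C^\circ$. By Lemma \ref{L:const}, the cycle $\sum_{p\in H_t}p$ has the same invariant for all $t\in C^\circ(\C)$. By \eqref{E:kernel}, $H_t$ is constant. This proves the claim, and Lemma \ref{L:bezout} bounds the number of components.

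(2) For $k=1$ we can use the single set
\[
\Sigma=\{\mathrm{ev}_p^j\otimes u: p\in X(K),\ u\in E^\vee\setminus 0\},
\]
on which $p$ is a morphism. This is the cone over $X\times\PP(E^\vee)$ embedded by $\cO(j,1)$. The product $\PP^M\times\PP(E^\vee)$ is cut out by quadrics in this embedding. Inside it, $X\times\PP(E^\vee)$ is cut out by forms of bidegree $(Dj,D)$, which are restrictions of forms of degree $D$. So $\Lambda\cap\Sigma$ has at most $D^{r-1}$ components, and each gives at most one point of $X$ by the argument for (1).
\end{proof}

\begin{proof}[Proof of Theorems \ref{T:ci} and \ref{T:ambient}]
Let $B\subset\bigoplus S_{d_i}$ parametrize the smooth complete intersections in $Y$, where $Y=\PP^{n+c}$ for Theorem \ref{T:ci}. We recall the positivity of $\cT$ from \cite{V96} and \cite{Fak}.

Choose $a\ge1$ such that $T_Y(a)$ is generated by derivations $\xi=\sum\xi_l\,\partial/\partial x_l$, $\xi_l\in S_{a+1}$, that preserve the ideal of $Y$. For projective space we take $a=1$. There is an exact sequence
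\[
0\longrightarrow \bigoplus M_{d_i}|_X\longrightarrow\cT\longrightarrow T_Y|_X\longrightarrow0,
\qquad M_d=\ker(S_d\otimes\cO\to\cO(d)).
\]
The bundle $M_d(1)$ is generated by the sections $x\otimes yP-y\otimes xP$, with $x,y\in S_1$ and $P\in S_{d-1}$. If $F_1,\dots,F_c$ are the equations of $X$, then $\xi F_i\in S_a\cdot S_{d_i}$, so each $\xi$ lifts to a section of $\cT(a)$. Hence $\cT(a)$ is globally generated. Now
\[
\cF(-j)=\wedge^n(\cT(a))\otimes K_Y\Big(\sum d_i-na-j\Big).
\]
For $j=2k-1$ this is globally generated when $\sum d_i$ is large. For $Y=\PP^{n+c}$ it is globally generated when $j=\sum(d_i-1)-(2n+1)$. Both theorems follow from Proposition \ref{P:gg}.
\end{proof}

It remains to prove Theorem \ref{T:main}, where $\cF(-1)$ need not be globally generated.

\section{Differential equations and finiteness}\label{S:crit}

In low degree we shall recover a point from its invariant only up to finitely many choices. These choices vary with $b$, so they are not parametrized by a constant variety, and the proof of Proposition \ref{P:gg} does not apply. We show instead that the invariants of points lying in $\Lambda$ form a set that is both countable and constructible.

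We keep the notation of \S\ref{S:inv}. Fix a subspace $E\subset H^0(X,\cF)$ defined over $K_0$, and regard $\delta$ as taking values in $W=E^\vee$.

\subsection{Countability}

\begin{lem}\label{L:count}
Let $K'\subset K$ be a finite extension of $K_0$. Only countably many $w\in W(K')$ are of the form $\delta(p)$ with $p\in X(K)$.
\end{lem}

\begin{proof}
The map $\delta$ commutes with $\mathrm{Gal}(K/K')$. So if $\delta(p)=w\in W(K')$, and $z$ is the sum of the $e$ conjugates of $p$ over $K'$, then $\delta(z)=ew$.

Choose a projective complex variety $\cX'$ with a morphism to a projective model of $K'$ whose generic fibre is the $K'$-form of $X$. Then $z$ is the restriction of an $N$-cycle on $\cX'$. By Lemma \ref{L:const}, algebraically equivalent $N$-cycles on $\cX'$ restrict to zero-cycles with the same invariant. There are only countably many algebraic equivalence classes.
\end{proof}

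\subsection{Jet spaces}

Let $Y$ be a smooth variety over $K_0$, and spread it out to a smooth morphism $\cY\to B$. Let $J(Y)$ be the $K_0$-variety of pairs consisting of a point $y$ and a splitting of $T_{\cY,y}\to T_B$. This construction is functorial in $Y$, and for the generic fibre of $\cX$ it gives the jets of Definition \ref{D:delta}. We use three immediate properties.
\begin{enumerate}
\item Every $y\in Y(K)$ has a canonical lift $\iota(y)\in J(Y)(K)$, given by the tangent space of the corresponding section. It is functorial in $Y$.
\item If $Y\to Y'$ is unramified, two jets at the same point of $Y$ with the same image in $J(Y')$ are equal.
\item For the vector space $W$ we have $J(W)\cong W^{N+1}$ and
$\iota(w)=(w,\partial_1w,\dots,\partial_Nw)$, where the $\partial_i$ are a basis of the derivations of $K_0/\C$, applied to the coordinates of $w$. In particular, $\iota$ is $\C$-linear.
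\end{enumerate}

\subsection{Criterion for finiteness}

\begin{prop}\label{P:crit}
Let $X^\circ\subset X$ be an open set defined over $K_0$. Suppose that for every nonzero $w\in W(K)$, only finitely many $p\in X^\circ(K)$ carry a jet $\theta$ with $\delta(p,\theta)=w$. Then there is a constant $A$ such that, for all $\Gamma$,
\[
|\{p\in X^\circ(K): [p]\in\Gamma,\ \delta(p)\ne0\}|\le A^r.
\]
\end{prop}

\begin{proof}
Let $I\subset W\times X^\circ$ be the set of pairs $(w,p)$ with $w\ne0$ and $w=\delta(p,\theta)$ for some $\theta$. It is constructible and defined over $K_0$. Its fibres over $W$ are finite, so they have at most $e$ points for some $e$. By generic smoothness and Noetherian induction, $I$ is a finite union of smooth locally closed $K_0$-varieties $I_\alpha$, each unramified over $W$.

A point of $J(I_\alpha)$ over $(w,p)$ induces a jet $\theta$ at $p$. Let $R_\alpha\subset J(I_\alpha)$ be the closed subset where $\delta(p,\theta)=w$, and let $\Sigma\subset J(W)$ be the union of the images of the $R_\alpha$. This is a constructible set that does not depend on $\Gamma$. We claim that, for $w\in W(K)$,
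\begin{equation}\label{E:defin}
\iota(w)\in\Sigma\iff w\ne0\text{ and } w=\delta(p)\text{ for some }p\in X^\circ(K).
\end{equation}
If the right side holds, then $(w,p)$ lies in some $I_\alpha$, and $\iota(w,p)$ is a point of $R_\alpha$ mapping to $\iota(w)$. Conversely, let $\rho\in R_\alpha(K)$ map to $\iota(w)$. It lies over a point $(w,p)\in I_\alpha(K)$. The jets $\rho$ and $\iota(w,p)$ have the same image in $J(W)$, so they are equal by property (2). Hence $\rho$ induces $\theta_p$, and $\delta(p)=w$.

Let $\Lambda$ be the complex span of $\delta(\Gamma)$. It is contained in $W(K')$ for some finite extension $K'$ of $K_0$. By \eqref{E:defin} and Lemma \ref{L:count}, the set $\Lambda\cap\iota^{-1}(\Sigma)$ is countable. Write $\Sigma$ as a union of $l$ locally closed sets whose closures are defined in degree at most $D$. By property (3) and Lemma \ref{L:bezout}, $\Lambda\cap\iota^{-1}(\Sigma)$ is a union of at most $lD^r$ irreducible complex varieties. Being countable, each of them is a point. So we may take $A=elD$.
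\end{proof}

\section{Hypersurfaces of degree $d\ge(3n+4)/2$}\label{S:hyp}

In this section $X\subset\PP^{n+1}$ is a hypersurface of degree $d$, and $m=d-n-2$. Thus $K_X=\cO_X(m)$, and the hypothesis of Theorem \ref{T:main} reads
\begin{equation}\label{E:range}
2m\ge n.
\end{equation}
The plan is as follows. We write down a space $E$ of sections of $\cF$. In \S\ref{S:nondeg} we show that a nonzero invariant confines the point to finitely many lines and conics, which verifies the hypothesis of Proposition \ref{P:crit} for $X^\circ=X\setminus Z$. In \S\ref{S:deg} we show that a point with zero invariant lies in $Z$. These two statements prove the theorem.

\subsection{A versal family}

Let $V=S_1^\vee$, and let $\mathfrak g$ be the space of linear vector fields on $V$. If $F\in S_d$ defines a smooth hypersurface, its partial derivatives form a regular sequence, so $\xi\mapsto\xi F$ is injective on $\mathfrak g$. Fix such a form $F_0$ and a complement $T$ of $\mathfrak gF_0$ in $S_d$. Let $B$ be the open subset of $F_0+T$ consisting of smooth forms $F$ with
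\[
S_d=T\oplus\mathfrak gF.
\]
The map $\GL(V)\times B\to S_d$ is \'etale, so a very general hypersurface is projectively equivalent to a very general member of this family. From now on $F$ is the equation of the geometric generic fibre $X$.

The fibre $\cT_p$ consists of the pairs $(G,v)\in T\times T_p\PP^{n+1}$ with $G(p)+dF(v)=0$. The fibre of $M_d$ at $p$ is $I_p(d)$. There is a bundle map
\[
\tau:M_d|_X\longrightarrow\cT,\qquad \tau(G+\xi F)=(G,\xi(p))\quad(G\in T,\ \xi\in\mathfrak g).
\]
For a jet $\theta$ at $p$, write $Q=T_{X,p}$ and
\[
\nu=\theta\circ\tau:I_p(d)\longrightarrow Q.
\]
Since $\theta$ is the identity on $Q$,
\begin{equation}\label{E:equiv}
\nu(\xi F)=\xi(p)\quad\text{for all $\xi\in\mathfrak g$ tangent to $X$ at $p$}.
\end{equation}
In particular, $\nu$ is surjective, and $\nu(x\,\partial_iF)=0$ for all $x\in I_p(1)$ and all $i$.

\subsection{A space of test forms}

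For $P\in S_{d-1}$ and $\omega=y_0\wedge\dots\wedge y_k\in\wedge^{k+1}S_1$, put
\[
s(\omega,P)=\sum_{i=0}^k(-1)^iy_i\otimes\big(y_0P\wedge\dots\wedge\widehat{y_iP}\wedge\dots\wedge y_kP\big),
\]
and extend linearly in $\omega$. This is a section of $(\wedge^kM_d)(1)$. Its value at $p$ is obtained from the contraction $i_p\omega\in\wedge^kI_p(1)$ by multiplying each factor by $P$; we denote it by $P\cdot i_p\omega$. The case $k=0$ is allowed and gives a linear form.

Let $E\subset H^0(X,\cF)$ be spanned by the images under $\tau$ of the products
\[
s=s(\omega_1,P_1)\wedge\dots\wedge s(\omega_m,P_m),\qquad \omega_i\in\wedge^{k_i+1}S_1,\quad \sum k_i=n.
\]
It is defined over $K_0$. For a trivialization of $\wedge^nQ$ that does not depend on $s$,
\begin{equation}\label{E:value}
\delta(p,\theta)(s)=\bigwedge_{i=1}^m\nu(P_i\cdot i_p\omega_i)\in\wedge^nQ.
\end{equation}

\subsection{Nonzero invariants}\label{S:nondeg}

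\begin{prop}\label{P:nonzero}
Let $w\in E^\vee$ be nonzero. The points $p\in X$ that carry a jet $\theta$ with $\delta(p,\theta)=w$ lie on a finite union of lines and conics.
\end{prop}

\begin{proof}
Choose a product $s$ with $w(s)\ne0$. By \eqref{E:range}, some $k_i$ is at most $2$, say $k=k_1\le2$. Let $s'$ be the product of the other factors, and define
\[
\Phi:S_{d-1}\longrightarrow\wedge^{k+1}V,\qquad \Phi(P)(\omega)=w(s(\omega,P)\wedge s').
\]
This is a nonzero polynomial map that depends only on $w$ and $s'$.

Suppose that $\delta(p,\theta)=w$. Then $\nu(s'(p))$ is a nonzero decomposable element of $\wedge^{n-k}Q$. Let $\lambda_1,\dots,\lambda_k\in Q^\vee$ be a basis of the annihilator of the corresponding subspace. Let $v_a(P)\in V/p=I_p(1)^\vee$ be the functional $x\mapsto\lambda_a\nu(xP)$. By \eqref{E:value},
\begin{equation}\label{E:Phi}
\Phi(P)=\gamma\cdot p\wedge v_1(P)\wedge\dots\wedge v_k(P)
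\end{equation}
with $\gamma\ne0$ independent of $P$. So every nonzero $\Phi(P)$ represents a $k$-plane through $p$.

If $k\le1$, or if $k=2$ and two of these planes are distinct, then $p$ lies on a line determined by $\Phi$. Otherwise $\Phi(P)=q(P)\Phi_0$, where $\Phi_0$ represents a plane $\Pi$ and $q$ is a nonzero quadratic form. By \eqref{E:Phi}, $v_a(P)$ lies in $\Pi$ modulo $p$ for general $P$, hence for all $P$. So $\lambda_a\nu$ vanishes on $I_\Pi(d)$, and $q$ depends only on $P|_\Pi$. After rescaling $\lambda_1$, we are in the situation of the next lemma, which completes the proof.
\end{proof}

\begin{lem}\label{L:plane}
Fix a plane $\Pi$ and a nonzero quadratic form $q$ on $H^0(\cO_\Pi(d-1))$. Consider the points $p\in X\cap\Pi$ for which there are a jet $\theta$, independent functionals $\lambda_1,\lambda_2\in Q^\vee$ vanishing on $\nu(I_\Pi(d))$, and linear forms $x_1,x_2$ on $\Pi$ cutting out $p$, such that
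\[
q=\det(e_{ab}),\qquad e_{ab}(P)=\lambda_a\nu(x_bP).
\]
These points lie on a finite union of lines and conics.
\end{lem}

This lemma is needed only when $2m=n$, as for the quintic surface. We prove it in \S\ref{S:plane}.

\subsection{Zero invariants}\label{S:deg}

For a line $\ell$ through $p$, put $Q_\ell=Q/\nu(I_\ell(d))$. We start with linear algebra that applies to every jet.

\begin{lem}\label{L:line}
If $\delta(p,\theta)$ vanishes on $E$, then $\dim Q_\ell\ge m+1$ for some line $\ell$ through $p$.
\end{lem}

\begin{proof}
Call a \emph{block} a subspace $\Span\{\nu(xP),\nu(yP)\}\subset Q$, with $P\in S_{d-1}$ and $x,y\in I_p(1)$. Blocks are parametrized by an affine space, and they span $Q$. Say that $h$ blocks are \emph{independent} if their sum has dimension $2h$, and take $h$ maximal. Such a sum is completed to $Q$ by $n-2h$ vectors of the form $\nu(xP)$. If $n-h\le m$, then \eqref{E:value} is nonzero for a product with $h$ factors having $k_i=2$, with $n-2h$ factors having $k_i=1$, and with the remaining factors having $k_i=0$. Therefore
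\begin{equation}\label{E:h}
n-h\ge m+1,\qquad n-2h\ge 2m+2-n\ge2.
\end{equation}

We use the following observation. Let $Q'$ be a quotient of $Q$ of dimension at least $2$ in which every block has an image of dimension at most $1$. The maps $I_p(1)\to Q'$, $x\mapsto\nu(xP)$, form a linear space of maps of rank at most one. The nonzero maps in such a space have a common image or a common kernel. Since the images span $Q'$, they have a common kernel, which is $I_\ell(1)$ for a line $\ell$ through $p$. So $Q'$ is a quotient of $Q_\ell$. Moreover, a nonzero quotient of $Q$ is a quotient of $Q_\ell$ for at most one $\ell$, because the ideals of two distinct lines through $p$ generate $I_p$.

Let $U$ be the sum of $h$ independent blocks. By maximality of $h$ and \eqref{E:h}, the observation applies to $Q/U$ and gives a line $\ell(U)$. We claim that this line does not depend on the blocks.

There is nothing to prove if $h=0$. Otherwise let $U_0$ be the sum of $h-1$ of them. The two-dimensional images of blocks in $Q/U_0$ meet pairwise, by maximality of $h$. They come from a dense set of parameters, so they span $Q/U_0$, which has dimension at least $4$. Pairwise incident lines in a projective space are coplanar or concurrent. Hence these images contain a common nonzero vector $u$. The observation applies to $(Q/U_0)/Ku$ and gives a line depending only on $U_0$. For any choice of the last block, $Q/U$ is a nonzero quotient of this space, so that line is $\ell(U)$. Thus $\ell(U)$ is unchanged when one block is replaced. Any independent $h$-tuple can be changed into a general one by replacing one block at a time, which proves the claim.

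Call this line $\ell$, and now take $h$ general blocks. Their images in $Q_\ell$ are spanned by $h$ general vectors. The quotient of $Q_\ell$ by these vectors is $Q/U$, which has dimension $n-2h>0$. So the vectors are independent, and $\dim Q_\ell=n-h\ge m+1$.
\end{proof}

The next step uses the fact that $\theta_p$ is the derivative of an actual section.

\begin{prop}\label{P:zero}
If $p\in X(K)$ and $\delta(p)$ vanishes on $E$, then $p\in Z$.
\end{prop}

\begin{proof}
Apply Lemma \ref{L:line} to $\theta_p$. We obtain a line $\ell$ over $K$ with $a=\dim Q_\ell\ge m+1$. Spread out $p$ and $\ell$ over an \'etale $B'\to B$, with $B'$ irreducible, on which $\dim Q_\ell$ is constant.

Let $\mathrm{Fl}$ be the variety of pointed lines, which has dimension $2n+1$. Let $\cY\subset S_d\times \mathrm{Fl}$ be the closure of the $\GL(V)$-translates of the triples $(F_b,p_b,\ell_b)$, $b\in B'$. Near a general point, $\cY$ is the graph of a local holomorphic map $F\mapsto(p(F),\ell(F))$ that is $\GL(V)$-equivariant. For the rest of the proof we work over $\C$ at such a point. Equivariance gives $dp(\xi F)=-\xi(p)$, and by definition $\theta_p(G,v)=v-dp(G)$ for $G\in T$. Hence
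\begin{equation}\label{E:dp}
\nu=-dp\quad\text{on } I_p(d).
\end{equation}

Fix the flag $p=(1,0,\dots,0)$, $\ell=\{x_2=\dots=x_{n+1}=0\}$, and let $Y$ be a component of the fibre of $\cY$ over it. Since $\mathrm{Fl}$ is homogeneous, $Y$ has codimension $2n$ in $I_p(d)$, and its general point is a general point of $\cY$ up to translation. It is invariant under the stabilizer of the flag, which is connected.

Let $R=H^0(\cO_\ell(d)(-p))$, a space of dimension $d$. Let $\cG\subset R$ be the closure of the image of $Y$ under restriction to $\ell$, and let $z$ be its codimension. For general $F\in Y$, the point $f=F|_\ell$ is a smooth point of $\cG$, and $T_FY\to T_f\cG$ is surjective.

The vector fields $x_1\partial_i$, $2\le i\le n+1$, vanish at $p$ and move $\ell$ in all directions among the lines through $p$. So \eqref{E:dp} gives
\[
\ker\nu=T_FY+\Span\{x_1\partial_iF: 2\le i\le n+1\}.
\]
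Writing $g_i=(x_1\partial_iF)|_\ell$, we obtain
\begin{equation}\label{E:Ql}
Q_\ell=R\big/\big(T_f\cG+\Span\{g_2,\dots,g_{n+1}\}\big).
\end{equation}
Thus the $n$ vectors $g_i$ have rank $z-a$ in the $z$-dimensional space $R/T_f\cG$. Put $t=n-(z-a)\ge0$.

The linear map $I_p(d)\to R^{n+1}$, $F\mapsto(f,g_2,\dots,g_{n+1})$, is surjective. The $z\times n$ matrices of rank $z-a$ have codimension $at$. So a dense open subset of $Y$ lies in a locus of codimension $z+at$ in $I_p(d)$. Hence $2n\ge z+at$, that is,
\[
n\ge a+(a-1)t.
\]
If $t\ge1$, then $n\ge2a-1\ge2m+1$, contrary to \eqref{E:range}. So $t=0$ and
\[
z=n+a\ge n+m+1=d-1.
\]

Therefore $\dim\cG\le1$. By invariance, $T_f\cG$ contains $f$ and $x_1\partial_0f$. If $f\ne0$, it is then an eigenvector of the nilpotent operator $x_1\partial_0$, so $\partial_0f=0$. In all cases $f$ is a multiple of $x_1^d$. This holds on all of $\cY$, so $p\in Z$.
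\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main} and Corollary \ref{C:sharp}]
Every line in $X$ lies in $Z$. There is no smooth conic in $X$, since conics in $\PP^{n+1}$ depend on $3n+2$ parameters and each imposes $2d+1>3n+2$ conditions on $F$. So every line or conic meets $X^\circ=X\setminus Z$ in a finite set. By Proposition \ref{P:nonzero}, the hypothesis of Proposition \ref{P:crit} holds. By Proposition \ref{P:zero}, $\delta(p)\ne0$ for all $p\in X^\circ(K)$. This gives the bound $A^r$, where $A$ depends only on the family, hence only on $n$ and $d$. The last assertion of the theorem follows from Lemma \ref{L:Z}(1).

If $n\ge2$ and $d\ge2n+1$, then $2d\ge3n+4$ and $Z$ is finite by Lemma \ref{L:Z}(2). If $d\le 2n$, then $X(\Q o)$ is infinite by Lemma \ref{L:Z}(3).
\end{proof}

\subsection{Invariants supported on a plane}\label{S:plane}

We still owe the proof of Lemma \ref{L:plane}.

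\begin{proof}[Proof of Lemma \ref{L:plane}]
All forms are taken on $\Pi$. For a functional $e$ on forms of some degree and a linear form $y$, write $(y\circ e)(P)=e(yP)$, and say that $y$ \emph{kills} $e$ if $y\circ e=0$. A functional killed by two independent linear forms is a multiple of evaluation at their common zero.

Let $p$ be a point as in the lemma. By \eqref{E:equiv}, the $e_{ab}$ vanish on all the partial derivatives of $F$. These have no common zero. Hence
\begin{equation}\label{E:noeval}
\text{a nonzero $e_{ab}$ is not killed by two independent linear forms.}
\end{equation}
This holds for every choice of the bases $\lambda_a$ and $x_b$. From the definition we also have
\begin{equation}\label{E:syz}
x_1\circ e_{a2}=x_2\circ e_{a1}\qquad(a=1,2).
\end{equation}
View $e=(e_{ab})$ as a linear map to the space of $2\times2$ matrices, and let $L$ be its image.

\emph{Case 1: $q$ is reducible.} Then either $\dim L\le2$, or $\dim L=3$ and $\det$ is degenerate on $L$. In both cases the orthogonal complement of $L$ with respect to $\det$ contains a matrix of rank one. After a change of the two bases, this says that $e_{11}=0$. Then $e_{12}$ is one of the linear factors of $q$, and $x_1$ kills it by \eqref{E:syz}. By \eqref{E:noeval}, that factor determines the line $\{x_1=0\}$, which contains $p$. So $p$ lies on one of at most two lines determined by $q$.

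\emph{Case 2: $q$ is irreducible.} Then $\det$ is nondegenerate on $L$, and $\ker e$ is the radical of $q$. By Witt's extension theorem, $q$ determines $e$ up to the orthogonal group of $\det$. This group is generated by row and column operations and by transposition. Row and column operations correspond to changes of the two bases. So it suffices to treat the points $p$ that give one fixed matrix $e$, and we may assume that there is at least one. Put
\[
\cK=\{(y_1,y_2)\in H^0(\cO_\Pi(1))^{\oplus 2}: y_1\circ e_{a2}=y_2\circ e_{a1}\text{ for }a=1,2\}.
\]
By \eqref{E:syz}, $p$ is the common zero of an independent pair in $\cK$. If $\dim\cK\le2$, the points $p$ lie in the image of the quadratic map $(y_1,y_2)\mapsto y_1\wedge y_2$ on $\PP(\cK)$, which is contained in a line or a conic.

Suppose that $\dim\cK\ge3$. Then $\PP(\cK)\subset\PP^5$ meets the Segre threefold of dependent pairs. After a column operation, $(0,y)\in\cK$ for some $y\ne0$, so $y$ kills $e_{11}$ and $e_{21}$. As $q$ is irreducible, $e_{11}\ne0$. By \eqref{E:noeval}, the projection $(y_1,y_2)\mapsto y_1$ has a kernel of dimension at most $1$ on $\cK$, so its image has dimension at least $2$. Every $y_1$ in this image satisfies
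\[
y_1\circ(y\circ e_{a2})=y_2\circ(y\circ e_{a1})=0.
\]
Hence $y\circ e_{12}$ and $y\circ e_{22}$ are multiples of the same point evaluation. After a row operation, $y$ kills both $e_{11}$ and $e_{12}$.

Extend $y$ to a linear form on $\PP^{n+1}$. For each point $p$ under consideration, we have shown that $\lambda_1\nu(yG)=0$ for all $G\in I_p(d-1)$. Take $G=\partial_vF$, where $v\in V$ represents a tangent vector to $X$ at $p$. By \eqref{E:equiv}, $\nu(y\,\partial_vF)=y(p)v$. Since $\lambda_1\ne0$, it follows that $y(p)=0$. So all these points lie on the line $\Pi\cap\{y=0\}$.
\end{proof}

\appendix

\section{Elementary facts on lines of maximal contact}\label{S:app}

The following facts about the locus \eqref{E:Z} are well known (see \cite{V98} and \cite{CR}). We include the short proofs.

\begin{lem}\label{L:Z}
Let $X\subset\PP^{n+1}$ be a general hypersurface of degree $d$.
\begin{enumerate}
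\item Every point of $Z$ has class $o$ in $\CH_0(X)_\Q$.
\item The set $Z$ is closed, and $\dim Z\le2n+1-d$.
\item If $d\le2n$, then $\dim Z\ge1$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The Gysin restriction of any line $\ell$ to $X$ is $d\cdot o$. If $\ell$ meets $X$ only at $p$, it equals $d[p]$. If $\ell\subset X$, it is a cycle of degree $d$ on $\ell$, so it equals $d[p]$ for every $p\in\ell$.

(2) The set $Z$ is the image of the closed set $\Delta\subset \mathrm{Fl}$ of pointed lines with contact order at least $d$. Each pointed line imposes $d$ independent linear conditions on $F$, and $\dim \mathrm{Fl}=2n+1$.

(3) Take $F=x_1^d+\sum_{i=2}^{n+1}x_iG_i(x_0,x_1)$ and the flag used in the proof of Proposition \ref{P:zero}. At that flag, the differential of the equations of $\Delta$ is
\[
(t,(y_i))\longmapsto d\,t\,x_0x_1^{d-1}+\sum_{i=2}^{n+1} y_iG_i\pmod{x_1^d}.
\]
Here $t$ moves $p$ along $\ell$, and the binary linear forms $y_i$ move $\ell$. Since $d\le2n$, we can choose the $G_i$ to be monomials such that the sums $\sum y_iG_i$ already give all binary forms of degree $d$ modulo $x_1^d$. Then the differential is surjective, and its kernel contains a vector with $t\ne0$. So $\Delta$ is smooth at this flag and its projection to $\PP^{n+1}$ is not constant. By the implicit function theorem, the same holds at a nearby flag for every $F$ close to this one, and hence $\dim Z\ge 1$ for general $F$.
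\end{proof}

\end{document}
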